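\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sT}{\mathsf{T}}
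\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclarePairedDelimiter{\inner}{\langle}{\rangle}

\title{The K-theoretic GW/PT correspondence holds\\ for $3$-folds with a torus action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We prove the K-theoretic GW/PT correspondence for every smooth
  semi-projective $3$-fold with a non-trivial torus action, and for
  every smooth projective $3$-fold which is birationally ruled. It
  identifies, degree by degree in the equivariant parameters, the
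  Nekrasov--Okounkov counts of stable pairs with the Gromov--Witten
  invariants of a local Calabi--Yau $5$-fold. A transcendence argument
  on the resolved conifold reduces the statement to the cohomological
  descendent correspondence. We prove the latter for these $3$-folds
  by showing that it is a birational invariant, and by deducing the
  case of $Y \times \bP^1$ from Pardon's theorem.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Stable pairs and $5$-folds}

\subsubsection{}
\label{sec:setup}

Throughout, a torus $\sT$, possibly trivial, acts on a smooth connected
quasi-projective complex $3$-fold $X$. We assume that $X$ is {\it
  semi-projective}: for some cocharacter $\sigma$ of $\sT$, the fixed
locus $X^\sigma$ is projective and $\lim_{s \to 0} \sigma(s)x$ exists
for all $x \in X$. Examples are projective $3$-folds, total spaces of
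vector bundles over projective curves and surfaces, and projective
crepant resolutions of conical singularities.

Fix equivariant line bundles with $\cL_1 \otimes \cL_2 \cong \cK_X$,
and set $l_i \coloneqq c_1(\cL_i)$. Then
\[ Z \coloneqq \Tot(\cL_1 \oplus \cL_2) \]
is a Calabi--Yau $5$-fold. An additional torus $\bC^\times_y$ scales
its fibers with weights $y = e^\ep$ and $y^{-1}$, and $\sT \times
\bC^\times_y$ preserves the volume form. Write $\bQ(t)$ for the
fraction field of $H^*_\sT(\pt)$. For a numerical curve class $\beta$,
let $d_\beta \coloneqq c_1(X) \cdot \beta$.

\subsubsection{}

Let $\PT_{\beta,n}(X)$ be the moduli scheme of stable pairs, with
universal sheaf $\bF$. Nekrasov and Okounkov \cite{NO} attach to $Z$
the series of {\it K-theoretic PT invariants}
\begin{equation} \label{eq:ZPT}
  \sZ^\PT_\beta \coloneqq (-1)^{l_1 \cdot \beta} y^{-\frac{d_\beta}{2}} \sum_n (-y)^n \chi\Big(\PT_{\beta,n}(X), \cO^\vir \otimes \big(\cK_\vir \otimes \det R\Gamma(\bF \otimes (\cL_1 - \cL_2))\big)^{\frac12}\Big),
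\end{equation}
defined by $\sT$-localization. We apply the Chern character to each
coefficient and decompose by degree in $t$. Each homogeneous component
of $\sZ^\PT_\beta$ lies in $\bQ(t)((y^{1/2}))$.

\subsubsection{}

Let $\overline M'_g(X, \beta)$ be the moduli stack of stable maps with
possibly disconnected domain and no contracted connected component.
The equivariant {\it Gromov--Witten (GW) series} of $Z$ is
\begin{equation} \label{eq:ZGW}
  \sZ^\GW_\beta \coloneqq \sum_g \int_{[\overline M'_g(X, \beta)]^\vir} \frac{1}{e\big(R\pi_* f^*(y\cL_1 \oplus y^{-1}\cL_2)\big)}.
\end{equation}
Its genus-$g$ term is a rational function of $(t, \ep)$, homogeneous of
degree $2g-2$, which we expand at $\ep = \infty$. Each component of
$\sZ^\GW_\beta$ of fixed degree in $t$ then lies in $\bQ(t)((\ep))$.

\begin{definition}
  A Laurent series in $y^{1/2}$ {\it matches} a Laurent series in
  $\ep$ if they are the expansions of a single rational function of
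  $y^{1/2}$, at $y = 0$ and at $y^{1/2} = e^{\ep/2}$ respectively.
\end{definition}

\subsection{The main theorem and its scope}

\subsubsection{}

\begin{theorem}[K-theoretic GW/PT correspondence] \label{thm:main}
  Suppose that $\sT$ acts non-trivially on $X$, or that $X$ is
  birational to $Y \times \bP^1$ for a surface $Y$. Then, for all
  $\cL_1$, $\cL_2$ and $\beta$,
  \[ \sZ^\PT_\beta = \sZ^\GW_\beta \]
  in the sense that their components of each degree in $t$ match.
\end{theorem}

\subsubsection{}

For $X$ Calabi--Yau, $\cL_i$ trivial and $\sT$ preserving the volume
form, this equality is the conjecture of Maulik, Nekrasov, Okounkov and
Pandharipande \cite{MNOP}. In general, Nekrasov and Okounkov predict
that \eqref{eq:ZPT} is an index of membranes in $Z$. Brini and Schuler
\cite{BS} proposed that this index is computed by \eqref{eq:ZGW}, and
conjectured the resulting equality; see also \cite[Conjecture A]{HS}.
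For toric $X$, the vertex correspondence of Kuhn, Liu and Thimm
\cite{KLT} compares K-theoretic counts of stable pairs with those of
ideal sheaves. Theorem~\ref{thm:main} compares them with stable maps.

The cases in the literature restrict the torus weights. They include
the resolved conifold and the Nekrasov--Shatashvili limit of local
$\bP^2$ \cite{BS}, and strip geometries \cite{HS}; see also
\cite{Sch}. For general weights, Holmes and Schuler \cite{HS} give
numerical evidence, and Giacchetto, Pandharipande and Schuler
\cite{GPS} derive the case of local curves in degree one from
conjectural formulas for quintuple Hodge integrals.

Much more is known in cohomology. Pandharipande and Pixton prove a
correspondence with descendents for toric $3$-folds \cite{PP14} and,
for even classes, for Fano and Calabi--Yau complete intersections in
products of projective spaces \cite{PP17}. With primary insertions,
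Pardon \cite{Par} treats $3$-folds with nef anticanonical bundle, and
Maulik and Ranganathan \cite{MR} treat toric pairs.

\subsubsection{}

\begin{corollary}
  Let $X$ be a semi-projective Calabi--Yau $3$-fold whose volume form
  has non-trivial $\sT$-weight, and let $Z = X \times \bC^2$.
  \begin{enumerate}[label=(\roman*)]
  \item The refined GW/PT correspondence of \cite{BS} holds for $X$, in
    the sense of Theorem~\ref{thm:main}.
  \item (Rigidity) If $\PT_{\beta,n}(X)$ is proper for all $n$, then
    $\sZ^\GW_\beta$ depends only on the two weights of $\bC^2$.
  \end{enumerate}
\end{corollary}

Part (i) is a special case of the theorem. Part (ii) follows from it
and the rigidity of the stable pair counts \cite[Proposition 7.5]{NO}.

The theorem also gives a form of the duality conjectured in \cite{NO}.
If one equivariant $5$-fold $Z$ is presented as in \S\ref{sec:setup}
over two different $3$-folds, both satisfying the hypotheses, then
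their K-theoretic PT series resum to the same GW series.

\subsubsection{}

Two parts of the conjectural picture are not proved here.

First, \eqref{eq:ZPT} is expected to be rational in $y^{1/2}$ before
expanding in $t$. We prove this only for each homogeneous component.
Whenever the stronger rationality holds, multiplying by a denominator
shows that $\sZ^\GW_\beta$ is literally the Chern character of that
rational function.

Second, we do not treat projective $3$-folds which are not birationally
ruled. For these, Theorem~\ref{thm:implication} below reduces the
K-theoretic conjecture to a cohomological one.

\subsection{Strategy and tools}

\subsubsection{}

Say that a projective $3$-fold {\it satisfies (D)} if the equivariant
descendent correspondence of \cite{PP14} holds for it, with arbitrary
cohomology classes. The precise statement is
Definition~\ref{def:D}.

\begin{theorem} \label{thm:implication}
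  If a smooth projective equivariant compactification of $X$ satisfies
  (D), then the conclusion of Theorem~\ref{thm:main} holds for $X$.
\end{theorem}

By Riemann--Roch, both \eqref{eq:ZPT} and \eqref{eq:ZGW} are descendent
series of $X$ (\S\ref{sec:descendents}). So the theorem amounts to a
universal identity for the correspondence matrix of \cite{PP14}. We
prove it in \S\ref{sec:identity} without any formula for this matrix.
On the resolved conifold, the leading term of a discrepancy is a
combination of multiple polylogarithms of weight at least two, while
its derivative is algebraic. It therefore vanishes there. This leaves a
short list of possible discrepancies, which $\bP^1 \times \bC^2$ rules
out.

\subsubsection{}

\begin{theorem} \label{thm:D}
  Property (D) is an equivariant birational invariant of smooth
  projective $3$-folds. It holds if $\sT$ acts non-trivially, and it
  holds for $3$-folds birational to $Y \times \bP^1$.
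\end{theorem}

Birational invariance (\S\ref{sec:birational}) uses the triangularity
between descendent and relative invariants found by Maulik and
Pandharipande \cite{MP} and by Hu, Li and Ruan \cite{HLR}, in the
spirit of \cite{PP17}. We arrange the argument
(\S\ref{sec:degeneration}) so that its inputs are statements about
absolute invariants.

A $3$-fold with a $\bC^\times$-action is equivariantly birational to
$Y \times \bP^1$, where the surface $Y$ is arbitrary. In
\S\ref{sec:ruled} we twist this $\bP^1$-bundle until the curves near
its zero section satisfy Pardon's positivity hypothesis. His theorem
gives only primary insertions. We produce descendents by blowing up
points of $Y$ and varying the twist along the exceptional curves.
Finally we remove the twist by polynomiality.

\section{Descendents}
\label{sec:descendents}

\subsection{The descendent correspondence}

\subsubsection{}
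\label{sec:classes}

Let $X$ be projective. From now on, a {\it class} $\beta$ is the
functional $\int_z\colon H^*_\sT(X) \to H^*_\sT(\pt)$ of an effective
$\sT$-invariant $1$-cycle $z$. The class is locally constant on the
$\sT$-fixed loci of both moduli spaces, and there are finitely many
classes of each degree. An invariant {\it in class $\beta$} is the sum
of the localization contributions of the corresponding fixed
components. If $\sT$ acts through a larger torus, its invariants are
specializations of finite sums of invariants for that torus.

We also allow smooth projective families $X \to B$ over a smooth
projective base with trivial $\sT$-action, which satisfy the
Leray--Hirsch condition. Then invariants take values in $H^*(B) \otimes
\bQ(t)$, and tangent bundles and diagonals are relative to $B$.

\subsubsection{}

\begin{lemma} \label{lem:open}
  Let $X$ be semi-projective and $\overline X$ be a smooth projective
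  equivariant compactification. If an effective invariant cycle $z$ on
  $\overline X$ has the same class as a cycle supported in $X$, then
  $z$ is supported in $X$.
\end{lemma}

\begin{proof}
  We may assume $X \neq \overline X$. The locus $X^\sigma$ is a union of
  components of $\overline X{}^\sigma$. Let $e$ be the idempotent, in
  localized $\sigma$-equivariant cohomology, of the other components.
  By semi-projectivity, an irreducible invariant curve lies in $X$, or
  lies in $\overline X \setminus X$, or is the closure of a
  $\sigma$-orbit whose limit at $0$ is in $X$ and whose limit at
  $\infty$ is not. The integral of $e$ vanishes on curves of the first
  two kinds. On the third kind it is the inverse of the tangent weight
  at $\infty$, which always has the same sign. So $\int_z e = 0$
  excludes the third kind. Then $\int_z e\omega = 0$, for an
  equivariant ample class $\omega$, excludes the second.
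\end{proof}

Extend $\cL_1$ to $\overline X$ and put $\cL_2 = \cK_{\overline X}
\otimes \cL_1^{-1}$. By the lemma, \eqref{eq:ZPT} and \eqref{eq:ZGW}
for $X$ are sums of the corresponding series for $\overline X$ over the
same finite set of classes. So it suffices to compare the two series on
projective $3$-folds, one class at a time.

\subsubsection{}

For $\gamma \in H^*_\sT(X)$, the descendent $\tau_k(\gamma)$ is the
pushforward of $\ch_{k+2}(\bF)\gamma$ along $X$ in PT theory, and is a
marking with insertion $\psi^k \mathrm{ev}^*\gamma$ in GW theory. Write
$\tau_{k_1} \cdots \tau_{k_r}(\gamma)$ for the product of $r$
descendents, applied to the K\"unneth decomposition of the pushforward
of $\gamma$ along the small diagonal $X \to X^r$. Adjoin $i$ to all
coefficients, put $\ep = iu$, and set
\[ \inner{F}^\PT_\beta \coloneqq y^{-\frac{d_\beta}{2}} \sum_n (-y)^n \int_{[\PT_{\beta,n}]^\vir} F, \qquad \inner{F}^\GW_\beta \coloneqq (-\ep)^{d_\beta} \sum_g u^{2g-2} \int_{[\overline M'_{g,r}(X,\beta)]^\vir} F. \]

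Pandharipande and Pixton define a universal operation $F \mapsto
\overline F$ by
\begin{equation} \label{eq:bar}
  \overline{\tau_{k_1}(\gamma_1) \cdots \tau_{k_r}(\gamma_r)} \coloneqq \sum_P \pm \prod_{S \in P} \sum_{m = (m_1, \ldots, m_p)} \tau_{m_1} \cdots \tau_{m_p}\Big(\widetilde{\mathsf K}_{k_S, m} \prod_{j \in S} \gamma_j\Big).
\end{equation}
Here $P$ runs over set partitions of $\{1, \ldots, r\}$, the sign is the
Koszul sign, $p \ge 1$, and $\widetilde{\mathsf K}_{k_S,m} \in
\bQ(i)[c_1,c_2,c_3]((u))$ is evaluated on the Chern classes of $X$. We
need only two of its properties \cite[Theorems 2, 3 and \S 7]{PP14}. It
preserves degree, if $\tau_k(\gamma)$ has complex degree $k - 1 + \deg
\gamma$ and $u$ has degree $0$. It is also triangular with respect to
$\sum_j (k_j + 1)$, with invertible diagonal entries.

\subsubsection{}

\begin{definition} \label{def:D}
  $X$ {\it satisfies (D)} if $\inner{F}^\PT_\beta$ matches
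  $\inner{\overline F}^\GW_\beta$ for every class $\beta$ and every
  product $F$ of descendents.
\end{definition}

Smooth projective toric $3$-folds satisfy (D) by \cite[Theorems 7 and
  8]{PP14}. The proof there is by capped localization, so it applies to
each invariant cycle separately. By \S\ref{sec:classes}, (D) then holds
for any torus acting through the dense one. By pullback from the
classifying space, it also holds for a family $X \to B$ of toric
$3$-folds associated to a torsor under the dense torus.

\subsection{Local insertions}

\subsubsection{}

\begin{definition}
  Let $R \coloneqq \bQ(i)[c_1,c_2,c_3,l]((u))$. Grade $R[\tau_0,
    \tau_1, \ldots]$ by $\deg c_k = k$, $\deg l = 1$, $\deg u = 0$ and
  $\deg \tau_k = k+2$. A {\it local insertion} is a formal sum $f =
  \sum_{j \ge 1} f_j$, where $f_j$ is homogeneous of degree $j+3$ and
  lies in the ideal generated by the $\tau_k$. We call $j$ the {\it
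    order}. We say $f$ is {\it symmetric} if $l \mapsto -l$ multiplies
  $f_j$ by $(-1)^j$.

  Given $(X, \cL_1, \cL_2)$, set $c_k = c_k(X)$ and $l = (l_1 -
  l_2)/2$. Let $\int f$ be obtained from $f$ by replacing each monomial
  $\gamma \tau_{k_1} \cdots \tau_{k_r}$, for $\gamma \in R$, with
  $\tau_{k_1} \cdots \tau_{k_r}(\gamma)$.
\end{definition}

The insertion $\int f_j$ has complex degree $j$. An insertion of degree
$j$ contributes to an invariant in degree $j - d_\beta$ in $t$, and we
call this the {\it order-$j$ part} of the invariant.

\subsubsection{}

\begin{proposition} \label{prop:local}
  There are symmetric local insertions $h^\PT$ and $h^\GW$, independent
  of $(X, \cL_1, \cL_2)$, with the following properties.
  \begin{enumerate}[label=(\roman*)]
  \item If $X$ satisfies (D), then $\sZ^\PT_\beta$ matches $(-1)^{l_1
    \cdot \beta}\inner{\exp \int h^\PT}^\GW_\beta$ in each order.
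  \item For every $X$, we have $\sZ^\GW_\beta = (-1)^{l_1 \cdot
    \beta}\inner{\exp \int h^\GW}^\GW_\beta$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  (i) Virtual Riemann--Roch \cite{FG} on the fixed loci, together with
  Grothendieck--Riemann--Roch for the determinant in \eqref{eq:ZPT},
  gives
  \begin{equation} \label{eq:RR}
    \sZ^\PT_\beta = (-1)^{l_1 \cdot \beta} \inner[\big]{\widehat A(T^\vir)\, e^{\tau_1(l)}}^\PT_\beta.
  \end{equation}
  The class $\log \widehat A(T^\vir)$ is a linear combination of the
  $\ch_{2k}(T^\vir)$ for $k \ge 1$, and $T^\vir = \chi(\cO, \bF) +
  \chi(\bF, \cO) - \chi(\bF, \bF)$. Applying
  Grothendieck--Riemann--Roch again, the integrand in \eqref{eq:RR} is
  $\exp \int f$. Here $f$ is $l\tau_1$ plus terms of even order which do
  not involve $l$, so $f$ is symmetric.

  Apply \eqref{eq:bar} to a product of monomials of $\int f$. Join two
  descendents if they lie in the same monomial or in the same block of
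  $P$. Each connected component is a composite of pullbacks and
  pushforwards along diagonals. So it is a single pushforward along a
  small diagonal, with a factor $c_3$ for each independent loop. By the
  exponential formula,
  \[ \overline{\exp \textstyle\int f} = \exp \textstyle\int h^\PT, \]
  where $h^\PT$ is the sum of the connected terms. Since \eqref{eq:bar}
  preserves degree and does not involve $l$, this is a symmetric local
  insertion.

  (ii) Put $R_i \coloneqq R\pi_*f^*\cL_i$. The integrand of
  \eqref{eq:ZGW} is
  \begin{equation} \label{eq:twist}
    \ep^{-\operatorname{rk} R_1} (-\ep)^{-\operatorname{rk} R_2} \exp \sum_{k \ge 1} \frac{(k-1)!}{\ep^k} \big((-1)^k \ch_k R_1 + \ch_k R_2\big),
  \end{equation}
  and the prefactor equals $(-1)^{l_1 \cdot \beta} (-\ep)^{d_\beta}
  u^{2g-2}$. By quantum Riemann--Roch \cite[Theorem 1]{CG}, which
  extends \cite{FP}, inserting the exponential in \eqref{eq:twist}
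  changes the total descendent potential by a constant factor and by
  exponentials of quantized quadratic Hamiltonians. Their coefficients
  are built from the classes $l_1$, $l_2$ and the Poincar\'e pairing.
  The proof consists of identities between virtual cycles, so it holds
  equivariantly and in each class.

  The total potential is the product of the potential of constant maps
  and the generating function of the brackets $\inner{-}^\GW$. Apply
  the operators to this product, set the descendent variables to zero,
  and divide by the term with $\beta = 0$. By Wick's formula, the
  result is the bracket of the exponential of a sum over connected
  graphs with at least one external leg. The graphs are built from
  terms of the Hamiltonians and from invariants of constant maps. The
  latter are integrals over $\overline M_{g,r} \times X$ of polynomials
  in $\psi$-classes, Hodge classes and the $c_k$. So, as in (i), each
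  graph contributes a universal class on a small diagonal.

  Let $h^\GW$ be the sum of these contributions. Every term of
  \eqref{eq:twist} has positive order. Hence finitely many graphs occur
  in each order, apart from the genera of the constant maps, which are
  recorded by $u$. Finally, $l \mapsto -l$ exchanges $l_1$ and $l_2$,
  which multiplies the $k$-th term of \eqref{eq:twist} by $(-1)^k$. So
  $h^\GW$ is symmetric.
\end{proof}

\section{The universal identity}
\label{sec:identity}

\subsection{Reduction to genus zero}

\subsubsection{}

\begin{theorem} \label{thm:identity}
  $h^\PT = h^\GW$.
\end{theorem}

By Proposition~\ref{prop:local} and Lemma~\ref{lem:open}, this implies
Theorem~\ref{thm:implication}. The proof occupies the rest of this
section. Suppose that $h^\PT - h^\GW \neq 0$, and let $\Delta$ be its
non-zero component of lowest order $j$.

\subsubsection{}
\label{sec:leading}

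Let $X$ be semi-projective and toric, with $\sT$ containing the dense
torus, and put $\sZ^* \coloneqq \sum_\beta Q^\beta \sZ^*_\beta$. Absorb
$(-1)^{l_1 \cdot \beta}(-\ep)^{d_\beta}$ into $Q^\beta$. By
Proposition~\ref{prop:local}, the order-$j$ part of $\log \sZ^\PT -
\log \sZ^\GW$, expanded in $u$, is
\begin{equation} \label{eq:discrepancy}
  \inner{\textstyle\int \Delta}^\GW \big/ \inner{1}^\GW.
\end{equation}

For a fixed point $x \in X$, let $e_x \coloneqq c_3(X)|_x$, and let
\[ \varphi^x_k \coloneqq \sum_{\beta \neq 0} Q^\beta \int_{[\overline M_{0,1}(X,\beta)]^\vir} \psi^k \mathrm{ev}^*[x], \qquad \cJ^x(\hbar) \coloneqq 1 + \sum_{k \ge 0} \varphi^x_k \hbar^{-k-2}. \]
The $\cJ^x$ are the restrictions of the small J-function to the fixed
points. The pushforward of $\gamma$ to $X^r$ is $\sum_x (\gamma|_x/e_x)
[x]^{\otimes r}$. Expanding in connected invariants,
\[ \inner[\big]{\tau_{k_1}([x]) \cdots \tau_{k_r}([x])}^\GW \big/ \inner{1}^\GW = u^{-2r}\big(\varphi^x_{k_1} \cdots \varphi^x_{k_r} + O(u^2)\big). \]

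Give $u$ weight $1$ and each $\tau_k$ weight $-2$. Let $N$ be the
lowest weight in $\Delta$, and let $\Delta_0(\tau; c, l)$ be the
weight-$N$ part of $\Delta$ at $u = 1$. This is a non-zero polynomial,
symmetric of order $j$. The coefficient of $u^N$ in
\eqref{eq:discrepancy} is
\begin{equation} \label{eq:E}
  \sE_X \coloneqq \sum_x \frac{\Delta_0(\varphi^x; c|_x, l|_x)}{e_x}.
\end{equation}

\subsection{The resolved conifold}

\subsubsection{}

Let $X = \Tot(\cO_{\bP^1}(-1)^{\oplus 2})$. The tangent weights at its
two fixed points $0$ and $\infty$ are
\[ (z, a, b), \qquad (-z, a+z, b+z). \]
Take the $\cL_i$ to be trivial bundles, with an extra factor of $\sT$
scaling them oppositely. Then $l$ is a fourth independent parameter,
with the same value at both fixed points. The weights of $\bC^2$ in $Z
= X \times \bC^2$ are $\ep_1 \coloneqq \ep + l_1$ and $\ep_2 \coloneqq
-\ep + l_2$. Write $[x] \coloneqq e^{x/2} - e^{-x/2}$. By \cite[\S
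  4]{KOO},
\begin{equation} \label{eq:conifold}
  \log \sZ^\PT = \sum_{n \ge 1} \frac{Q^n}{n\, [n\ep_1][n\ep_2]}.
\end{equation}

\subsubsection{}

\begin{lemma} \label{lem:algebraic}
  The series $Q\partial_Q \sE_X$ is an algebraic function of $Q$.
\end{lemma}

\begin{proof}
  Since $d_\beta = 0$, the series $\sE_X$ is a coefficient in the part
  of $\log \sZ^\PT - \log \sZ^\GW$ of total degree $j + N$ in $(t,
  \ep)$. This part is zero unless $j + N = 2g-2$ for some $g \ge 0$. In
  that degree, \eqref{eq:conifold} contributes a multiple of $\sum_n
  n^{2g-3}Q^n$, and $\log \sZ^\GW$ contributes the genus-$g$ potential
  $F_g$ of $Z$. Both are Laurent polynomials in $\ep_1, \ep_2$ of
  bounded degree, so it suffices to treat these two series.

  For $g = 0$, both equal $\sum_n Q^n/(n^3\ep_1\ep_2)$, by the
  Aspinwall--Morrison formula. For $g \ge 1$, the series $\sum_n
  n^{2g-2}Q^n$ is rational. The $5$-fold $Z$ is toric and
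  semi-projective. Givental's formula \cite{Giv} writes $Q\partial_Q
  F_g$ as a finite sum over stable graphs, whose terms are polynomials
  in the normalized idempotents, their norms and inverse norms, and the
  coefficients of the $R$-matrix. The $R$-matrix is given by the
  stationary phase expansion of the equivariant mirror
  \cite[Proposition 5.23]{Iri}, so its coefficients are algebraic
  functions of the mirror parameter. The I-function of $Z$ is $1 +
  O(\hbar^{-2})$, so this parameter is $Q$ itself. Hence $Q\partial_Q
  F_g$ is algebraic.
\end{proof}

\subsubsection{}
\label{sec:polylog}

Specialize $z, a, b, l$ to generic complex numbers. Let $\sH$ be the
equivariant cohomology of $X$, a $2$-dimensional vector space with its
Poincar\'e pairing. Quantum multiplication by the hyperplane class is
$A + \frac{Q}{1-Q}B$, where $A$ is classical multiplication and
\[ (B\gamma, \gamma') = \int_{\bP^1} \gamma \int_{\bP^1} \gamma'. \]
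The J-function is $S \cdot 1$, where the fundamental solution $S = 1 +
O(Q)$ satisfies
\[ d\big(Q^{A/\hbar} S\big) = Q^{A/\hbar} S \cdot \Big(\frac{A}{\hbar} \frac{dQ}{Q} + \frac{B}{\hbar} \frac{dQ}{1-Q}\Big). \]
Therefore
\begin{equation} \label{eq:S}
  Q^{A/\hbar} S = \sum_w \Li_w(Q)\, w(A/\hbar, B/\hbar).
\end{equation}
Here $w$ runs over words in two letters $x_0, x_1$, and the multiple
polylogarithm $\Li_w$ is the regularized iterated integral of $dQ/Q$
and $dQ/(1-Q)$. In particular $\Li_{x_0} = \log Q$.

The $\Li_w$ multiply by the shuffle product and are linearly
independent over $\bC(Q)$ \cite{MPH}. We use two consequences.
\begin{enumerate}[label=(\alph*)]
\item Their span over $\bC(Q)$ is a polynomial ring. So every algebraic
  function in it is rational.
\item Their span over $\bC$ is the coordinate ring of the group of
  group-like series in $x_0, x_1$. So a polynomial relation among the
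  $\Li_w$ holds for the coefficients of $\exp \xi$, for every Lie
  series $\xi$.
\end{enumerate}

By \eqref{eq:S}, the series $\varphi^x_k$ is a combination of $\Li_w$
with $w$ of length $k+2$. Hence $\sE_X = \sum_w \kappa_w \Li_w$, with
constants $\kappa_w$ and all words of length at least $2$. Then
\[ Q\partial_Q \sE_X = \sum_{w \neq \emptyset} \Big(\kappa_{wx_0} + \frac{Q}{1-Q}\kappa_{wx_1}\Big) \Li_w. \]
By Lemma~\ref{lem:algebraic} and (a), this is a rational function.
Linear independence forces all $\kappa_w = 0$. So $\sE_X = 0$.

\subsubsection{}

Define polynomials $\nu_k$ in the $\tau$'s, of degree $2k$, by
\[ \Big(1 + \sum_{k \ge 0} \tau_k \hbar^{-k-2}\Big)\Big(1 + \sum_{k \ge 0} \tau_k (-\hbar)^{-k-2}\Big) \eqqcolon 1 + \sum_{k \ge 1} \nu_k \hbar^{-2k}. \]
They are algebraically independent, since $\nu_k - 2\tau_{2k-2}$
involves only lower $\tau$'s.

\begin{lemma} \label{lem:kernel}
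  There are polynomials $f_k$ such that $\Delta_0 = \sum_k f_k(c_1, l)\,
  \nu_k$.
\end{lemma}

\begin{proof}
  By \S\ref{sec:polylog}(b), the expression \eqref{eq:E} still vanishes
  if the J-function is replaced by $\exp \xi(A/\hbar, B/\hbar) \cdot
  1$, for any Lie series $\xi$ without linear terms. We claim that
  these vectors include every $\cJ \in 1 + \hbar^{-2}\sH[[\hbar^{-1}]]$
  satisfying
  \begin{equation} \label{eq:unitary}
    (\cJ(\hbar), \cJ(-\hbar)) = (1, 1).
  \end{equation}

  The operators $A$ and $B$ are self-adjoint. They do not commute: in
  the fixed point basis, $A$ is diagonal with distinct entries and $B$
  has no zero entry. So their Lie brackets of length $n \ge 2$ span the
  skew-adjoint operators for even $n$, and the traceless self-adjoint
  operators for odd $n$. Also
  \[ (1, 1) = \frac{1}{e_0} + \frac{1}{e_\infty} = \frac{z+a+b}{ab(a+z)(b+z)} \neq 0. \]
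  Applied to $1$, the brackets of length $n$ therefore span $1^\perp$
  for even $n$, and $\sH$ for odd $n$. Now let $\cJ = 1 + v\hbar^{-n} +
  \cdots$ satisfy \eqref{eq:unitary}. If $n$ is even then $v \in
  1^\perp$. So in either case $v = \xi_n \cdot 1$ for a combination
  $\xi_n$ of brackets of length $n$. The operator
  $\exp(-\xi_n\hbar^{-n})$ removes $v$ and preserves
  \eqref{eq:unitary}. The claim follows by induction on $n$.

  In coordinates, \eqref{eq:unitary} says that
  \begin{equation} \label{eq:norms}
    \frac{\nu_k(\varphi^0)}{e_0} + \frac{\nu_k(\varphi^\infty)}{e_\infty} = 0 \qquad \text{for all } k.
  \end{equation}
  Given any $\cJ^0$, there is a unique solution $\cJ^\infty$ which is
  even in $\hbar$, and its coefficients are polynomials in the
  $\nu_k(\varphi^0)$. The vanishing of \eqref{eq:E} thus shows that
  $\Delta_0$ is a polynomial in the $\nu_k$. Write $\Delta_0 = \sum_I
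  f_I(c, l)\nu^I$, where $\nu^I$ is a monomial with $|I| \ge 1$
  factors. Substituting \eqref{eq:norms} into \eqref{eq:E}, the
  polynomial $p \coloneqq f_I c_3^{|I|-1}$ satisfies
  \[ p(z, a, b; l) = \pm p(-z, a+z, b+z; l). \]

  So $p^2$ is invariant under this reflection, as well as under
  permutations of $(z,a,b)$. Reflecting in the first coordinate and then
  in the second sends $(z, a, b)$ to $(a, b - c_1, z + c_1)$. Hence
  $p^2$ is invariant under translation by $(c_1, 0, -c_1)$ and its
  permutations. It is therefore constant on each plane $c_1 =
  \text{const} \neq 0$, and $p$ is a polynomial in $c_1$ and $l$. No
  such non-zero polynomial is divisible by $c_3$, so $f_I = 0$ unless
  $|I| = 1$.
\end{proof}

\subsection{The $3$-fold $\bP^1 \times \bC^2$}

\subsubsection{}

Now let $X = \bP^1 \times \bC^2$, with $\cL_1 = \cO(m)$ and $\cL_2 =
\cO(-2-m)$ for $m \in \bZ$. Specialize the tangent weights at $0$ and
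$\infty$ to $(z, s, -s)$ and $(-z, s, -s)$. The fixed loci of the moduli
spaces remain proper, so this specialization is well-defined.

\begin{lemma} \label{lem:second-test}
  For these weights, $\sZ^\PT = \sZ^\GW$.
\end{lemma}

\begin{proof}
  Stable pairs of degree $d$ and Euler characteristic $n$ are quasimaps
  of degree $n-d$ from $\bP^1$ to $\Hilb^d(\bC^2)$ \cite[\S
    4.3]{Oko}. The torus preserves the symplectic form, so the moment
  map equation deforms equivariantly. The deformed quiver variety is
  affine and has no unstable points, so it receives no quasimaps of
  positive degree. Hence only $\PT_{d,d}(X) = \Hilb^d(\bC^2)$
  contributes, and \eqref{eq:RR} gives
  \[ \sZ^\PT = \sum_\lambda \frac{\big((-1)^{m+1}Q\big)^{|\lambda|}\, e^{(m+1)c(\lambda)s}}{\prod_{\square \in \lambda} [h(\square)s]\,[-h(\square)s]}. \]
  Here $Q$ is not rescaled, $\lambda$ runs over partitions,
  $c(\lambda)$ is the sum of contents, and $h(\square)$ is the hook
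  length.

  On the other hand $Z = X' \times \bC^2$, where $X' = \Tot(\cO(m)
  \oplus \cO(-2-m))$ and the torus preserves the volume form of $X'$.
  By Mumford's relation, $\sZ^\GW$ is the GW partition function of $X'$
  with genus $g$ weighted by $(-s^2)^{g-1}$. The topological vertex
  \cite{LLLZ} evaluates this to the same sum over partitions; cf.
  \cite[\S 7]{BP}.
\end{proof}

\subsubsection{}

\begin{proof}[Proof of Theorem~\ref{thm:identity}.]
  Lemma~\ref{lem:second-test} gives $\sE_X = 0$ for $X = \bP^1 \times
  \bC^2$. Here
  \[ \cJ^0 = \sum_{d \ge 0} \frac{Q^d}{d!\, \hbar^d \prod_{k=1}^d (z + k\hbar)}. \]
  Since $e_\infty = -e_0$, the unitarity \eqref{eq:unitary} of the
  J-function gives $\nu_k(\varphi^0) = \nu_k(\varphi^\infty)$. This is a
  polynomial in $Q$ of degree $k$, with leading coefficient $\sum_d
  (d!(k-d)!)^{-2} \neq 0$. So these polynomials are linearly
  independent. We have $l|_0 - l|_\infty = (m+1)z$, and $l|_0$ is a free
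  parameter. By Lemma~\ref{lem:kernel},
  \[ f_k(z, l) = f_k(-z, l - (m+1)z) \qquad \text{for all } m \in \bZ. \]
  Hence $f_k$ is independent of $l$ and even in $c_1$. Then $\Delta_0$
  has even degree, so its order $j$ is odd. But a non-zero symmetric
  insertion which does not involve $l$ has even order. This is a
  contradiction.
\end{proof}

\section{Ingredients for degeneration}
\label{sec:degeneration}

\subsection{States and caps}

\subsubsection{}

Consider an equivariant degeneration of a projective $3$-fold to a
transverse union $U \cup_D W$, where $D$ is a smooth surface. We fix
the following data.
\begin{itemize}
\item A {\it background} $\prod_j (1 + s_j \tau_{k_j}(\gamma_j))$. The
  $\gamma_j$ are classes on the total space of the degeneration. The
  $s_j$ are variables of the same parity as $\gamma_j$, with $s_j^2 =
  0$.
\item Novikov monomials $Q^\beta$, multiplicative in $\beta$, which
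  vanish beyond a fixed degree. In each application we say which part
  of $\beta$ they record.
\end{itemize}
Let $\sA$ be the finite-dimensional local superalgebra generated by the
$s_j$, the $Q^\beta$ and, for families, $H^*(B)$. Let $\fm$ be its
maximal ideal.

Let $\sM^\PT_d$ be the equivariant cohomology of $\Hilb^d(D)$. Let
$\sM^\GW_d$ be the part of degree $d$ of
\[ \Sym \Big(\bigoplus_{\delta \ge 1} H^*_\sT(D)\Big), \]
where the $\delta$-th summand has degree $\delta$ and records a contact
point of order $\delta$. Extend scalars to $\sA \otimes
\bQ(t)((y^{1/2}))$ and $\sA \otimes \bQ(t)((u))$ respectively. The two
free modules have the same rank, by G\"ottsche's formula \cite{Got}.
Put $\sM^* \coloneqq \bigoplus_d \sM^*_d$.

\subsubsection{}
\label{sec:degeneration-formula}

\begin{definition}
  A {\it state} is a pair $\sv \in \sM^\PT \times \sM^\GW$. A {\it cap}
  is a pair $\sw$ of linear functionals on $\sM^\PT$ and $\sM^\GW$.
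  Their pairing $\inner{\sv, \sw}$ is a pair of series, and we say it
  {\it matches} if the two series match.
\end{definition}

The relative theories of $(U, D)$, with the background inserted and
summed over classes with weight $Q^\beta$, give a state $\sv$. Those of
$(W, D)$ give a cap $\sw$. We obtain further caps by adding descendents
supported on a subvariety $\Sigma \subset W$ disjoint from $D$, or by
prescribing the values of $\beta$ on classes supported on $\Sigma$. In
our degenerations, $\Sigma$ always extends to the nearby fibers.

In the GW component we always apply \eqref{eq:bar}, using the
logarithmic tangent bundle and the relative small diagonals as in
\cite[\S 1]{PP17}. These are the limits of the tangent bundle and of
the small diagonals of the general fiber. So each block of
\eqref{eq:bar} goes entirely to $U$ or entirely to $W$, and
\eqref{eq:bar} is compatible with the degeneration formulas \cite{Li,
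  LW}; see \cite[\S 1]{PP17}. We absorb the gluing factors into the
caps. The degeneration formulas then say that $\inner{\sv, \sw}$ is the
pair of series, for the general fiber, which (D) compares. They hold
separately for each class on the total space.

\subsection{Fiber classes}

\subsubsection{}
\label{sec:fock}

In this subsection we use only GW theory, with no background. Fix $d$.
Let $\sF$ be the symmetric algebra on $\sH_d \coloneqq
\bigoplus_{\delta \le d} H^*_\sT(D)$, modulo terms of degree greater
than $d$. We view the restriction of a GW cap to $\sM^\GW_{\le d}$ as an
element of $\sF$, so that disjoint union of curves becomes
multiplication. Call contact points {\it ends}. After rescaling each cap
by a scalar, and $\sF$ by a fixed diagonal automorphism, a connected
curve of genus $g$ with $e$ ends has weight $u^{2g-2+2e}$. If $e \ge
1$, the exponent is non-negative, and it is zero only for $(g, e) =
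(0, 1)$.

\subsubsection{}

\begin{lemma}[{cf. \cite{MP, HLR}}] \label{lem:fiber}
  Let $W = \bP(N \oplus \cO)$ and $D = \bP(N)$, for a vector bundle $N$
  of rank $\rho$ on a smooth projective $\Sigma$. Consider the GW caps
  of $W$, summed over fiber classes, whose insertions are products of
  descendents supported on the zero section $\iota\colon \Sigma \to W$.
  Modulo $u$, they span $\sF$.
\end{lemma}

\begin{proof}
  It suffices to prove this at $t = 0$. For a formal linear combination
  $\mathbf s$ of the descendents $\tau_k(\iota_*\gamma)$, let
  $v(\mathbf s) \in \sH_d$ be the generating function of connected
  invariants of genus $0$ with one end. Modulo $u$, the cap with
  insertion $\exp \mathbf s$ is $\exp v(\mathbf s)$.

  We claim that the differential of $v$ at $0$ is surjective. Let $h$
  be the hyperplane class on $D$. Pair $\tau_k(\iota_*\gamma)$ with an
  end of order $\delta$ carrying $h^p\gamma'$, where $0 \le p < \rho$
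  and $\gamma, \gamma' \in H^*(\Sigma)$. The result is $\int_\Sigma
  \gamma\gamma' c$, for a characteristic class $c$ of $N$ of degree
  \[ k - (\rho\delta - 1 - p). \]
  This vanishes if the degree is negative. If the degree is zero, $c$ is
  a relative invariant of $(\bP^\rho, \bP^{\rho-1})$, which is non-zero
  by \cite[\S 7]{HLR}. The map $(\delta, p) \mapsto \rho\delta - 1 - p$
  is a bijection onto $\{0, \ldots, \rho d - 1\}$. So the differential
  is block triangular with invertible diagonal blocks, proving the
  claim.

  If a linear functional $\lambda$ on $\sF$ kills all the caps, then the
  polynomial $x \mapsto \lambda(\exp x)$ on $\sH_d$ vanishes on a formal
  neighborhood of $v(0)$. So it is zero, and hence $\lambda = 0$.
\end{proof}

The operation \eqref{eq:bar} preserves the algebra generated by the
$\tau_k(\iota_*\gamma)$, and is invertible on it by triangularity. So,
after inverting $u$, the caps with insertions of the form $\overline F$
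also span $\sF$.

\subsection{Matched states}

\subsubsection{}
\label{sec:test}

Let $U_0$ and $W_0$ both denote $\bP(N_{D/U} \oplus \cO)$, taken
relative to the section with normal bundle $N_{D/U}$ and $N_{D/W}$
respectively. Call the other section the {\it far section}. Then $U_0
\cup_D W$ is a degeneration of $W$, and $U \cup_D W_0$ is a
degeneration of $U$. Backgrounds and Novikov monomials on $U_0$ and
$W_0$ are defined via the projection to $D$.

A {\it test state} is a state of $U_0$ with a prescribed degree along
the far section, called its {\it far degree}, and with additional
descendents supported there. A {\it test cap} is defined in the same
way using $W_0$. We assume:
\begin{enumerate}[label=(A\arabic*)]
\item the $3$-fold $U_0$ satisfies (D);
\item every non-zero effective class $\alpha$ in $D$ with $Q^\alpha =
  1$ has $N_{D/U} \cdot \alpha < 0$.
\end{enumerate}

\subsubsection{}

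\begin{lemma} \label{lem:basis}
  The GW components of the test caps separate the points of
  $\sM^\GW/\fm$. There is a set $\{\sv_i\}$ of test states which is a
  basis of both $\sM^\PT$ and $\sM^\GW$.
\end{lemma}

\begin{proof}
  Work modulo $\fm$, which suffices since $\fm$ is nilpotent. By (A2),
  a test state of far degree $d$ lies in $\sM_{\le d}$, and a test cap
  of far degree $d$ vanishes on $\sM_{<d}$. In both cases the component
  of degree $d$ comes from fiber classes. Lemma~\ref{lem:fiber} with
  $\rho = 1$ gives the first claim. It also lets us choose test states
  $\sv_i$ such that, for every $d$, those of far degree at most $d$ form
  a basis of $\sM^\GW_{\le d}$.

  Choose test caps whose pairings with this basis form an invertible
  matrix on the GW side. These pairings are invariants of $U_0$, so they
  match by (A1). The matrix is therefore invertible on the PT side too.
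  Hence the same $\sv_i$ are linearly independent in $\sM^\PT_{\le d}$,
  and they form a basis because the ranks agree.
\end{proof}

\subsubsection{}

\begin{definition}
  A state is {\it matched} if its coordinates in the basis $\{\sv_i\}$
  match. A cap is {\it matched} if its pairings with all $\sv_i$ match.
\end{definition}

\begin{proposition} \label{prop:matched}
  Assume (A1) and (A2).
  \begin{enumerate}[label=(\roman*)]
  \item The pairing of a matched state with a matched cap matches.
  \item If $W$ satisfies (D), then its caps are matched.
  \item Suppose both components of $\sv$ lie in the span of $\sv_1,
    \ldots, \sv_n$. Let $\mathcal W$ be a set of matched caps whose GW
    components separate the points of this span modulo $\fm$. If
    $\inner{\sv, \sw}$ matches for all $\sw \in \mathcal W$, then $\sv$
    is matched.
  \item If $U$ satisfies (D), then its state is matched.
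  \end{enumerate}
\end{proposition}

\begin{proof}
  Part (i) is linearity. Part (ii) holds because the $\inner{\sv_i,
    \sw}$ are invariants of $W$. For (iii), choose $\sw_1, \ldots,
  \sw_n \in \mathcal W$ such that the matrix $\inner{\sv_i, \sw_k}$ is
  invertible modulo $\fm$, hence invertible. The coordinates $x_i$ of
  $\sv$ are the unique solution of $\sum_i x_i \inner{\sv_i, \sw_k} =
  \inner{\sv, \sw_k}$. On the two sides, this system is the expansion of
  one system with rational coefficients. Part (iv) is (iii) applied to
  the test caps, which are matched by (A1) and (ii).
\end{proof}

\subsubsection{}
\label{sec:restricted}

In \S\ref{sec:ruled} we keep only those cycles which have no component
in a given union of $\sT$-fixed surfaces. This is a condition on the
class, and it is inherited by both parts of any splitting. So
\S\S\ref{sec:test}--\ref{prop:matched} remain valid, and (D) is needed
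only in those classes.

The restriction may force all ends to lie on some of the components of
$D^\sT$. We then replace $\sM^*$ by the corresponding direct summands
under localization. These are the state spaces of an open subset of
$D$, so their ranks still agree. Lemma~\ref{lem:fiber} holds for them by
projection.

\section{Birational invariance}
\label{sec:birational}

\subsection{Bundles over curves}

\subsubsection{}

\begin{proposition} \label{prop:bundles}
  Let $S$ be a smooth projective toric surface with torus $\sT$. Let $X
  \to C$ be the $S$-bundle associated to a $\sT$-torsor on a smooth
  projective curve. Then $X$ satisfies (D).
\end{proposition}

Related cases are treated in \cite{PP17}. The use of monodromy to
control odd classes goes back to \cite{OP}, and we follow the form it
takes in \cite{ABPZ}.

\begin{proof}
  If $C$ has genus $g = 0$, then $X$ is toric. In general, deform the
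  torsor so that its line bundles are multiples of one point $c_0 \in
  C$. Then $X$ extends over the moduli of pairs $(C, c_0)$. The
  monodromy acts on
  \[ H^*_\sT(X) = H^*(C) \otimes H^*_\sT(S) \]
  through $\Sp(2g, \bZ)$, and it fixes all curve classes.

  Fix $k_1, \ldots, k_r$ and $\phi_1, \ldots, \phi_r \in H^*_\sT(S)$.
  Both sides of (D) for $\prod_j \tau_{k_j}(\gamma_j \phi_j)$ are
  $\Sp(2g)$-invariant linear functions of $\gamma_1 \otimes \cdots
  \otimes \gamma_r \in H^*(C^r)$. So they are determined by their values
  on invariant classes. By the first fundamental theorem of invariant
  theory, these are spanned by exterior products of the unit, the point
  class, and the diagonal in $C^2$. It therefore suffices to consider
  backgrounds made of descendents of even classes, and of insertions
  \begin{equation} \label{eq:fiberwise}
    \int_{c \in C} \tau_k(\phi|_{X_c})\, \tau_{k'}(\phi'|_{X_c}).
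  \end{equation}

  Degenerate $C$ to two rational curves meeting at $g+1$ points. This
  degenerates $X$ to $U \cup_D W$, where $U$ and $W$ are toric and $D$ is
  a disjoint union of copies of $S$. The even classes extend to the
  total space.

  The discussion of \S\ref{sec:degeneration-formula} applies to the
  insertions \eqref{eq:fiberwise} too. Indeed, the expanded targets are
  $S$-bundles over expanded curves, and \eqref{eq:fiberwise} extends as
  an integral over the expanded curve, which splits as a sum over the
  two sides. After applying \eqref{eq:bar}, the markings fall into
  groups, each constrained to a single fiber of the expanded target.
  Each group goes entirely to one side. Loops contribute powers of
  $c_1(T_C)$, which we extend by the logarithmic tangent bundle. We use
  the same rule on the $\bP^1$ factors of $U_0$ and $W_0$. On the
  smoothings of $U_0 \cup W$, $U \cup W_0$ and $U_0 \cup W_0$, the
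  result is a combination of ordinary descendents, by the K\"unneth
  formula on $\bP^1$.

  Let $Q^\beta$ record the class in the total space, which determines
  the class in $X$. Then (A2) is vacuous, and (A1) holds because $U_0$
  is a disjoint union of toric $3$-folds. We conclude by parts (i), (ii)
  and (iv) of Proposition~\ref{prop:matched}.
\end{proof}

\subsection{Blow-ups}

\subsubsection{}

\begin{proposition} \label{prop:blowup}
  Let $X$ be projective and $\Sigma \subset X$ be a fixed point or a
  smooth connected invariant curve. Then $X$ satisfies (D) if and only
  if $\widetilde X \coloneqq \Bl_\Sigma X$ does.
\end{proposition}

\begin{proof}
  Let $N$ be the normal bundle of $\Sigma$. Put $U \coloneqq \widetilde
  X$, $D \coloneqq \bP(N)$ and $W \coloneqq \bP(N \oplus \cO)$. Then $X$
  degenerates to $U \cup_D W$, and $\widetilde X$ degenerates to $U
  \cup_D W_0$. Use backgrounds pulled back from $X$, and let $Q^\beta$
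  record the pushforward to $X$. Both degenerations produce the same
  state $\sv$. Assumption (A2) holds since $N_{D/U} = \cO(-1)$.

  The $3$-folds $W$ and $U_0 = \Bl_\Sigma W$ satisfy (D). Indeed, $N$
  deforms equivariantly to a sum of line bundles. If $\Sigma$ is a
  point, or a curve with non-trivial action, the deformed $3$-folds are
  toric. Otherwise Proposition~\ref{prop:bundles} applies to them. So
  (A1) holds, and the caps of $W$ and $W_0$ are matched.

  If $\widetilde X$ satisfies (D), then $\sv$ is matched by
  Proposition~\ref{prop:matched}(iv). Pairing it with the cap of $W$
  gives (D) for $X$.

  Conversely, suppose that $X$ satisfies (D). Consider the caps of $W$
  with additional descendents on $\Sigma$. By Lemma~\ref{lem:fiber},
  they separate the points of $\sM^\GW/\fm$. Their pairings with $\sv$
  are invariants of $X$, so they match. Hence $\sv$ is matched, by
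  Proposition~\ref{prop:matched}(iii).

  The cohomology $H^*_\sT(\widetilde X)$ is spanned by pullbacks from
  $X$ and by classes supported on $D$. The latter specialize to the far
  section of $W_0$. A curve class on $\widetilde X$ is determined by its
  pushforward to $X$ and its values on classes supported on $D$. So
  every descendent invariant of $\widetilde X$ is a combination of
  coefficients of pairings of $\sv$ with caps of $W_0$. These pairings
  match.
\end{proof}

\subsubsection{}
\label{sec:weak-factorization}

By equivariant weak factorization \cite{AKMW, AT}, a $\sT$-equivariant
birational map between smooth projective varieties is a composite of
blow-ups and blow-downs of smooth projective varieties along smooth
invariant centers. So Proposition~\ref{prop:blowup} proves that (D) is
an equivariant birational invariant.

\section{Ruled $3$-folds}
\label{sec:ruled}

\subsection{Primary insertions}

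\subsubsection{}

Fix a smooth projective surface $Y$. We consider families $\cY \to B$
obtained from $Y \times B$ by successively blowing up sections. For a
line bundle $L$ on $\cY$, let $\sP(\cY, L)$ be the completion of
$\Tot(L)$ to a $\bP^1$-bundle. Let $\sT = \bC^\times$ scale $L$ with
weight $t$. The fixed locus consists of the zero section $\cY_0$ and
the section at infinity $\cY_\infty$.

An invariant cycle consists of a curve in $\cY_0$, a curve in
$\cY_\infty$, and $k$ fibers. By localization, its class is equivalent
to the triple $(\beta_0, \beta_\infty, k)$, where $\beta_0$ and
$\beta_\infty$ are the numerical classes of the two curves. Also by
localization, we need only descendents of classes pushed forward from
$\cY_0$ or $\cY_\infty$. These make sense for all $L$ at once.

\subsubsection{}

We use Pardon's theorem \cite[Theorem 1.7]{Par} in the following form.
Let $X \to B$ be a smooth projective family of $3$-folds. Call a
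$1$-cycle in a fiber {\it semi-Fano} if $c_1$ is non-negative on each
of its components. For every compactly supported cohomology class on
the open locus of semi-Fano cycles, the PT and GW series of its
pullbacks match.

\begin{lemma} \label{lem:primary}
  If $L - \cK_{\cY/B}$ is nef on fibers, then $\inner{1}^\PT$ matches
  $\inner{1}^\GW$ on $\sP(\cY, L)$ in every class $(\beta_0, 0, k)$.
\end{lemma}

\begin{proof}
  The first Chern class is $(L - \cK_{\cY/B}) + 2[\cY_\infty]$. So the
  open locus $\cZ$ of cycles with no component in $\cY_\infty$ consists
  of semi-Fano cycles. The invariant cycles of class $(\beta_0, 0, k)$
  form a compact, open and closed subset of $\cZ^\sT$. By the
  localization theorem, there is $\gamma \in H^*_{\sT,c}(\cZ)$ which
  restricts to a power $t^p$ on this subset, and to zero on the rest of
  $\cZ^\sT$. By virtual localization, inserting $\gamma$ in either
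  theory gives $t^p\inner{1}_{(\beta_0,0,k)}$.

  The equivariant integrals of $\gamma$, against any class from $B$, are
  ordinary integrals for the family $\sP(\cY \times \bP^n, L \boxtimes
  \cO(1))$ over $B \times \bP^n$, for large $n$. Pardon's theorem
  applies to them.
\end{proof}

\subsection{Descendents from exceptional curves}

\subsubsection{}

In the next two paragraphs we use only GW theory. Fix $d$ and a line
$\ell \subset \bP^2$. Let $\sF$ be the algebra of \S\ref{sec:fock} for
$D = \ell \times \bC$. Let $S_r$ be the blow-up of $\bP^2$ at $r$ points
away from $\ell$, possibly infinitely near, with total exceptional
divisors $E_1, \ldots, E_r$. For $a, m \in \bZ^r$, let $\sw(a, m) \in
\sF$ be the GW cap of
\[ \Tot\big(\cO_{S_r}(-\textstyle\sum_i a_iE_i)\big), \]
with no insertions, summed over the classes $\delta\ell - \sum_i m_iE_i$
for $\delta \le d$. It does not depend on the positions of the points.

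For an integer $a \ge 1$, put
\[ P_a(\psi) \coloneqq \prod_{k=0}^{a-1} (t + k\psi). \]
Call a finite set of positive integers {\it spanning} if its polynomials
$P_a$ span $\bQ(t)[\psi]/\psi^{2d}$. The coefficient of $\psi^k$ in
$t^{-a}P_a$ is a polynomial in $a$ of degree $2k$. So every infinite set
of positive integers contains a spanning set.

\subsubsection{}

\begin{lemma} \label{lem:exceptional}
  Choose spanning sets $A_{r,i}$ for $1 \le i \le r \le 2d$. The caps
  $\sw(a, m)$ with $0 \le r \le 2d$, $a_i \in A_{r,i}$ and $1 \le m_i
  \le d$ span $\sF$ over $\bQ(t)((u))$.
\end{lemma}

\begin{proof}
  First let $r = 1$. Let $\sw^\circ(a)$ be the part of $\sw(a, 1)$
  counting curves all of whose connected components meet $\ell$. The
  other connected components have class a multiple of $E \coloneqq E_1$.
  Dividing by their generating series shows that $\sw^\circ(a)$ is a
  linear combination of the $\sw(a, m)$ with $1 \le m \le d$.

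  Let $O_a$ be the insertion on $\bP^2 \times \bC$ consisting of one
  marking with $P_a(\psi)\,\mathrm{ev}^*\mathsf p$, where $\mathsf p$ is
  the point class of $\bP^2$. We claim that
  \begin{equation} \label{eq:Oa}
    \sw^\circ(a) \equiv \big(\text{cap of } \bP^2 \times \bC \text{ with insertion } O_a\big) \bmod u.
  \end{equation}

  Localize with respect to the torus of $\bP^2$, with weights $z_1, z_2$
  at the blown-up point. Modulo $u$, every connected component has genus
  $0$ and one end. Since $\ell$ has positive normal bundle, every
  connected part of the curve in the rubber contains an end. So each
  connected component of the preimage of the blown-up point is attached
  to exactly one edge. Consider such an edge, say the $\mu$-fold cover
  of the first axis, and put $\omega \coloneqq z_1/\mu$. We compare
  contributions with that of the bare edge in $\bP^2 \times \bC$.

  On $\bP^2 \times \bC$, the marking $O_a$ at the tip of the edge
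  contributes the factor $\mu z_2 P_a(-\omega)$.

  On the blow-up, passing to the proper transform of the edge
  contributes
  \[ \prod_{k=0}^{\mu-1} (z_2 - k\omega) \prod_{k=0}^{a\mu-1} (t - k\omega). \]
  A genus-$0$ tail of class $nE$ contributes the degree-$n$ term of the
  J-function of $\cO(-1) \oplus \cO(a)$ over $E$, at $\hbar = \omega$.
  For $a \ge 1$ the I-function of this toric $3$-fold is $1 +
  O(\hbar^{-2})$. By the mirror theorem \cite{CCIT}, the tail therefore
  contributes
  \[ \frac{\prod_{k=0}^{n-1} (z_1 - k\omega)}{n!\, \omega^n \prod_{k=1}^n (z_2 - z_1 + k\omega) \prod_{k=1}^{an} (t - az_1 + k\omega)}. \]
  The edge and the tail together meet $E$ with multiplicity $m' = \mu -
  n$. The product of the last two displays is zero for $m' < 0$, and
  otherwise equals
  \[ \binom{\mu}{m'} \prod_{k=0}^{m'-1} (z_2 - k\omega) \prod_{k=0}^{am'-1} (t - k\omega). \]
  The multiplicities $m'$ of all the edges sum to $1$. So one edge has
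  $m' = 1$ and contributes $\mu z_2 P_a(-\omega)$, and the others
  contribute $1$. The two graph sums agree, which proves \eqref{eq:Oa}.

  By Lemma~\ref{lem:fiber} with $\rho = 2$, there is a polynomial
  $\widetilde O_a \equiv O_a \bmod u$ in the $\tau_k(\mathsf p)$ whose
  cap is exactly $\sw^\circ(a)$. Degenerate $\bP^2$ to the normal cone
  of $r$ distinct points, and $S_r$ correspondingly. The new relative
  conditions have degree at most $d$. The degeneration formula shows
  that the cap with insertion $\widetilde O_{a_1} \cdots \widetilde
  O_{a_r}$ is a linear combination of the $\sw(a, m)$ with $1 \le m_i
  \le d$.

  Finally, work modulo $u$. The cap with insertion $\prod_i
  \tau_{k_i}(\mathsf p)$ vanishes for dimension reasons if $\sum_i (k_i +
  1) > 2d$. As the $A_{r,i}$ are spanning, the insertions $O_{a_1}
  \cdots O_{a_r}$ give the same span of caps as all products of
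  descendents. By Lemma~\ref{lem:fiber}, this span is $\sF$.
\end{proof}

\subsubsection{}

\begin{proposition} \label{prop:positive}
  Fix $\cY \to B$, a relative polarization, and integers $N, n \ge 0$.
  There is a line bundle $L_0$ on $\cY$ with the following property. If
  $L - L_0$ is nef on fibers, then (D) holds for $\sP(\cY, L)$, for
  products of at most $n$ descendents, in all classes $(\beta_0, 0, k)$
  with $\deg \beta_0 \le N$.
\end{proposition}

\begin{proof}
  We use induction on $n$, for all families and all $N$ at once. The
  case $n = 0$ is Lemma~\ref{lem:primary}.

  Treat $n-1$ descendents as the background. Base change along $\cY \to
  B$, so that the family acquires the diagonal section $p$. The last
  descendent is a pushforward, along this base change, of a class on the
  base times a descendent of $p \in \cY_0$ or $p \in \cY_\infty$. So we
  may assume that it is supported on the fiber over $p$. Base change
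  further to the projectivized tangent space at $p$, which is injective
  on cohomology.

  Define $\pi_r\colon \cY^{(r)} \to \cY$ by $r$ successive blow-ups. The
  first center is $p$, and the second is the tautological tangent
  direction. Each later center is the intersection of the last two
  exceptional curves. Put
  \[ X(a) \coloneqq \sP\big(\cY^{(r)}, \pi_r^*L - \textstyle\sum_i a_iE_i\big), \qquad a \in \bZ^r. \]

  Degenerate $\cY$ to the normal cone of $p$. The centers extend over
  this degeneration and specialize into the new component $\bP^2$, away
  from the double locus. We obtain degenerations of $\sP(\cY, L)$ to $U
  \cup_D W$, and of $X(a)$ to $U \cup_D W(a)$, with the same $U$. Pull
  back the classes in the background from $\cY$. Keep only cycles with
  no component at infinity, as in \S\ref{sec:restricted}. Let $Q^\beta$
  record $k$ and the pushforward of $\beta_0$ to $\cY$.

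  Fiberwise, $D = \ell \times \bP^1$, and all ends lie on $\ell \times
  \{0\}$. The families $U_0$, $W$ and $W(a)$ have toric fibers, and
  their structure groups reduce to the torus after passing to an affine
  bundle. So (A1) holds and their caps are matched. Assumption (A2)
  holds since $\ell$ has normal degree $-1$ in $U$.

  The multiplicity at $p$ of a curve of degree at most $N$ is bounded by
  some $d$, independent of $L$ and $k$. So the state $\sv$ of $U$ lies
  in $\sM_{\le d}$. The basis states of far degree at most $d$ span
  exactly $\sM_{\le d}$, because the fibers of $D \to \ell$ have normal
  degree zero.

  We now choose the line bundles. For $r \le 2d$ and $1 \le m_i \le d$,
  the classes $\beta_0 - \sum_i m_iE_i$ on $\cY^{(r)}$ have bounded
  degree. Let $L_0^{(r)}$ be given by the inductive hypothesis for this
  bound and for $n-1$ descendents. Choose spanning sets $A_{r,r},
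  A_{r,r-1}, \ldots, A_{r,1}$ in this order, each consisting of
  sufficiently large integers, so that
  \[ -\textstyle\sum_i a_iE_i - L_0^{(r)} \]
  is $\pi_r$-ample whenever $a_i \in A_{r,i}$ for all $i$. There are
  finitely many such tuples. Let $L_0$ be a multiple of the original
  polarization, large enough that adding $\pi_r^*L_0$ makes all these
  bundles nef on fibers.

  Suppose that $L - L_0$ is nef on fibers. Consider the caps of $W(a)$
  with prescribed multiplicities $1 \le m_i \le d$. Their pairings with
  $\sv$ are invariants of $X(a)$ with at most $n-1$ descendents, so they
  match. Modulo $\fm$, their GW components are the $\sw(a, m)$. By
  Lemma~\ref{lem:exceptional} and Proposition~\ref{prop:matched}(iii),
  the state $\sv$ is matched. Pairing it with the cap of $W$ which
  carries the last descendent completes the induction.
\end{proof}

\subsection{Removing the twist}

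\subsubsection{}

\begin{lemma} \label{lem:untwist}
  (D) holds for $Y \times \bP^1$ in all classes $(\beta_0, 0, k)$.
\end{lemma}

\begin{proof}
  Fix $\beta_0$, a bound on $k$, and a background. Let $C \subset Y$ be
  a smooth connected ample curve of degree greater than that of
  $\beta_0$. By Proposition~\ref{prop:positive}, the statement holds for
  $X_p \coloneqq \sP(Y, \cO(pC))$ for all $p \ge p_0$. We want it for $p
  = 0$.

  Degenerate $Y$ to the normal cone of $C$, and extend $\cO(pC)$ using
  the proper transform of $C \times \bA^1$. Then $X_p$ degenerates to $U
  \cup_D W^{(p)}$, where $U = Y \times \bP^1$ and $D = C \times \bP^1$
  are independent of $p$. Keep only cycles with no component at
  infinity, and let $Q^\beta$ record $k$ and the pushforward to $Y$. The
  $3$-folds $U_0$ and $W^{(p)}$ are bundles of toric surfaces over $C$.
  By Proposition~\ref{prop:bundles}, (A1) holds and the cap $\sw_p$ of
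  $W^{(p)}$ is matched. Assumption (A2) is vacuous.

  For degree reasons, no component of the curve dominates $C$. So all of
  $\beta_0$ lies in $U$, and we may work in the single module $\sM_d$,
  where $d \coloneqq C \cdot \beta_0$. Let $\sv \in \sM_d$ be the part of
  the state of $U$ in class $\beta_0$.

  Compute the GW component of $\sw_p$ by localization. The fixed loci and
  their virtual classes do not depend on $p$. The integrands depend on
  $p$ through the rank of $R\pi_*f^*\cO(pC)$, and polynomially through
  nilpotent cohomology classes. Hence, after multiplication by the
  scalar $(-t/\ep)^{pd}$, this component is a Laurent series in $u$ whose
  coefficients are polynomials in $p$. Its order in $u$ is bounded below
  independently of $p$.

  It follows that a $\bQ(t)((u))$-linear functional which kills
  $\sw_p^\GW$ for all $p \ge p_0$ also kills $\sw_0^\GW$. The space of
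  functionals on $\sM_d^\GW$ is finite-dimensional, so
  \[ \sw_0^\GW = \sum_{p \ge p_0} \kappa_p \sw_p^\GW \]
  for finitely many scalars $\kappa_p$. Evaluated on the basis
  $\{\sv_i\}$, this is a linear system for the $\kappa_p$ whose
  coefficients are rational in $y^{1/2}$, since the caps are matched. So
  we may take the $\kappa_p$ rational, and then the same identity holds
  for the PT components. Therefore $\inner{\sv, \sw_0} = \sum_p \kappa_p
  \inner{\sv, \sw_p}$ matches.
\end{proof}

\subsubsection{}

\begin{proposition} \label{prop:product}
  The $3$-fold $Y \times \bP^1$ satisfies (D), equivariantly for the
  action on $\bP^1$.
\end{proposition}

\begin{proof}
  By Lemma~\ref{lem:untwist} and the symmetry of $\bP^1$, (D) holds in
  the classes $(\beta_0, 0, k)$ and $(0, \beta_\infty, k)$. Degenerate
  $\bP^1$ equivariantly to a chain of two lines, so that $U$ and $W$ are
  copies of $Y \times \bP^1$ and $D = Y$.

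  The class $(\beta_0, \beta_\infty, k)$, viewed on the total space, has
  zero localization at the fixed component $D$. So cycles in this class
  have no component in $D$. They give a state of $U$ with curve
  $\beta_0$, and a cap of $W$ with curve $\beta_\infty$, both in degree
  $k$. Use test states and test caps in fiber classes only. Then (A1) is
  the case $(0, 0, k)$ of (D). The state is matched by the case
  $(\beta_0, 0, k)$, and the cap by the case $(0, \beta_\infty, k)$. So
  their pairing matches, by Proposition~\ref{prop:matched}.
\end{proof}

\subsubsection{}

\begin{proof}[Proof of Theorems~\ref{thm:D} and \ref{thm:main}.]
  Birational invariance was proved in \S\ref{sec:weak-factorization}.
  Let $X$ be projective. We may replace $\sT$ by its image in
  $\operatorname{Aut}(X)$, a torus of rank $r \le 3$. This torus acts
  generically freely, and torsors under it are Zariski-locally trivial.
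  So $X$ is equivariantly birational to $V \times (\bP^1)^r$, where $V$
  is smooth and projective of dimension $3-r$, with trivial action.

  For $r = 3$ this product is toric. For $r = 2$ it satisfies (D) by
  Proposition~\ref{prop:bundles}, and for $r = 1$ by
  Proposition~\ref{prop:product}. If $r = 0$ and $X$ is birational to $Y
  \times \bP^1$, we use the non-equivariant specialization of
  Proposition~\ref{prop:product}. This proves Theorem~\ref{thm:D}.

  For Theorem~\ref{thm:main}, apply Theorem~\ref{thm:D} to a smooth
  projective equivariant compactification of $X$, and then apply
  Theorem~\ref{thm:implication}.
\end{proof}

\phantomsection
\end{document}
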